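\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\ep{\varepsilon}
\def\p{\partial}
\def\dv{\operatorname{div}}
\def\Lip{\operatorname{Lip}}
\def\cR{\mathcal{R}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\n{\mathbf{n}}
\def\vs{\varsigma}
\def\wt{\widetilde}

\begin{document}

\title[Blowup for the Euler--Maxwell system with vorticity]{Finite time blowup of small solutions of the one-fluid Euler--Maxwell system in 3D with vorticity}
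\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The one-fluid Euler--Maxwell system governs a compressible gas of electrons coupled to the electromagnetic field it generates. In three dimensions, small localized perturbations of equilibrium are known to stay smooth forever if they are irrotational, and up to time $c/\delta$ if their vorticity has size $\delta$.

We prove that small data global regularity fails when vorticity is present. There are smooth compactly supported data, of size $O(\delta)$ in every weighted Sobolev norm, whose vorticity blows up at a time comparable to $1/\delta$. In particular, the lifespan bound of Ionescu and Lie is optimal. The singularity is not a shock: the density and the electromagnetic field stay bounded in $C^{1,\alpha}$ for every $\alpha<1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

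The electrons in a plasma are much lighter than the ions, and one often regards them as a compressible gas moving through a fixed uniform background of positive charge. This leads to the one-fluid Euler--Maxwell system. In the normalization of \cite{IL}, the density $1+n$, the velocity $v$, and the fields $E,B$ satisfy
\begin{equation}\label{EM}
\begin{cases}
\p_tn+\dv((1+n)v)=0,\\
\p_tv+v\cdot\nabla v+d\nabla n+E+v\times B=0,\\
\p_tE-\nabla\times B-(1+n)v=0,\\
\p_tB+\nabla\times E=0,\\
\dv B=0,\qquad \dv E+n=0,
\end{cases}
\end{equation}
on $\R^3$, where $d\in(0,1)$. The \emph{vorticity} $Y:=B-\nabla\times v$ solves $\p_tY=\nabla\times(v\times Y)$. Solutions with $Y=0$ are called irrotational.

Arbitrarily small smooth disturbances of a neutral gas can break down \cite{Si}. In a plasma the fields make the waves dispersive, and small localized irrotational solutions of \eqref{EM} are global \cite{GM,IP}. The vorticity does not disperse. The question we answer is whether all small smooth localized solutions are global when $Y\neq0$.

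\subsection{The main theorem} The answer is negative. Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $H^\infty=\bigcap_sH^s$.

\begin{theorem}\label{Main}
Let $d\in(0,1)$. There are $\ep_0,c>0$ such that, for every $\ep\in(0,\ep_0]$, there are a time $T_\ep\in[c/\ep,1/\ep]$ and a solution $(n,v,E,B)\in C^\infty([0,T_\ep):H^\infty(\R^3))$ of \eqref{EM} with the following properties.

(i) The initial data belong to $C_c^\infty(\R^3)$, the initial vorticity is supported in $\{|x|\le2\}$, and
\begin{equation}\label{small}
\|\langle x\rangle^N(n_0,v_0,E_0,B_0)\|_{H^N}\le C_N\ep\qquad\text{for every }N\geq0.
\end{equation}

(ii) The vorticity blows up at the origin: $\limsup_{t\uparrow T_\ep}|Y(t,0)|=\infty$.

(iii) The solution extends smoothly to $t=T_\ep$ away from $x=0$, and for every $\alpha\in(0,1)$
\begin{equation}\label{noshock}
\sup_{t<T_\ep}\big\{\|(n,E,B)(t)\|_{C^{1,\alpha}}+\|(v,\dv v)(t)\|_{C^{\alpha}}\big\}\le C_\alpha\ep .
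\end{equation}
The constants $C_N$ and $C_\alpha$ do not depend on $\ep$.
\end{theorem}

We compare this with the theorem of Ionescu--Lie. Let $\mathcal H^N$ be the $L^2$-based space defined by at most $N$ coordinate derivatives and rotation vector-fields. By \cite[Theorem 1.2]{IL} there is $\bar\epsilon>0$ such that, if the data satisfy the constraints in \eqref{EM} and
\begin{equation}\label{ILhyp}
\begin{split}
\|(n_0,v_0,E_0,B_0)\|_{\mathcal H^{100}}+\|\langle x\rangle^{1+10^{-6}}(1-\Delta)^3(n_0,v_0,E_0,B_0)\|_{\mathcal H^{52}}&\le\bar\epsilon,\\
\|\langle x\rangle^{1/2}Y_0\|_{\mathcal H^{52}}\le\delta&\le\bar\epsilon,
\end{split}
\end{equation}
then the solution exists on $[0,\bar\epsilon/\delta]$. All these norms are controlled by \eqref{small} with $N=100$. Taking $\ep$ to be a small multiple of $\delta$, we obtain the sharp order of the lifespan.

\begin{corollary}\label{Sharp}
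Let $T(\delta)$ be the infimum of the lifespans of the solutions whose data satisfy \eqref{ILhyp}. Then $\bar\epsilon/\delta\le T(\delta)\le C/\delta$ for all $\delta\in(0,\bar\epsilon]$, where $C$ depends only on $d$.
\end{corollary}

\begin{remark}
(i) By finite speed of propagation, a distant translate of our solution can be added to any global smooth solution with compactly supported data. Every such solution, irrotational or not, can therefore be made to blow up by a perturbation of size $O(\ep)$ in each unweighted space $H^N$.

(ii) We do not show that the blowup is stable or generic.
\end{remark}

\subsection{Previous work on regularity and breakdown} Guo \cite{Guo} discovered that the electric field prevents shocks in small irrotational solutions of the Euler--Poisson system. For \eqref{EM} the corresponding result is due to Germain--Masmoudi \cite{GM} and Ionescu--Pausader \cite{IP}. The two-fluid system was treated by Guo--Ionescu--Pausader \cite{GIP}, and the planar one-fluid system by Deng--Ionescu--Pausader \cite{DIP}. In the other direction, Guo--Tahvildar-Zadeh \cite{GT} proved breakdown for large spherically symmetric data.

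\subsubsection{Nontrivial vorticity} The lower bound $c/\delta$ was proved in \cite{IL}, and Sun \cite{Sun} obtained a bound of this type for the two-fluid system. As far as we know, it has remained open whether any small solution of \eqref{EM} has a finite lifespan.

\subsubsection{The incompressible Euler equations} Blowup from smooth data for these equations was obtained recently by OpenAI \cite{OAI} (see the exposition of Zheng \cite{Zh}), by Alp\"oge--Buckmaster--Coiculescu \cite{ABC}, and, with axial symmetry, by Shao--Wei--Zhang \cite{SWZ}. The constructions belong to the multiscale program of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see \cite{ABC} for the history.

Our growth mechanism is the one in \cite{OAI,ABC}. From these works we take the cascade of Craik--Criminale waves \cite{CC}, the reduced amplitude equation, the renewal of the geometry, and the one-sided wave profile. We also take the use of two-point problems for the displacement, which are coercive when the pressure Hessian is bounded above (compare \cite{Br}). Sections \ref{Amp} and \ref{Exp} adapt these ideas to \eqref{EM}, following mainly \cite{OAI,Zh}; the splitting into means and oscillations goes back to \cite{Ch}. Theorem \ref{Main} does not follow from the Euler results by a singular limit, since no stability of those singularities is known, and we use no theorem from these papers.

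\subsection{Main ideas of the proof} We construct a sequence of exact solutions. Each is obtained from the previous one by adding a shear wave of much higher frequency near the origin. The wave is initially negligible and is amplified by the preceding shear. The errors it creates must be removed without exciting the same instability. We therefore need to solve the linearized system with bounds that are \emph{polynomial} in the size of the background and uniform in $\ep$. There are three main ingredients.

\begin{itemize}
\item Coupled energy estimates. The second variation of the action is not coercive for \eqref{EM}, because of the sound and light waves. We split the perturbation into a vorticity component, which solves a two-point problem in time, and a dispersive component, which solves a Cauchy problem. The dispersive waves quickly leave the small region where the velocity gradient is large. A Morawetz estimate \cite{Mo} expresses this and makes the coupling a contraction.

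\item Regularity and correction. The coupling gains one derivative, since the waves do not travel with the fluid. This gives tame estimates at all orders for one fixed $\ep$. A Nash--Moser iteration then turns approximate solutions of finite order into exact ones.

\item Localization. Our solutions vary on the time scale $1/\ep$, which is far longer than the plasma period. They are therefore screened away from the support of the vorticity, and can be truncated.
\end{itemize}

\subsection{Organization} In section \ref{Pre} we rescale the system, state the main iteration proposition, and deduce Theorem \ref{Main}. Section \ref{Lem} contains some elementary lemmas. In section \ref{Ene} we prove the energy estimates, and in section \ref{Cor} we use them to correct approximate solutions. The iteration proposition is proved in sections \ref{Amp} and \ref{Exp}.

\section{Preliminaries}\label{Pre}

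\subsection{Rescaling} We set $(1+n,v,E,B)(t,x)=(\rho,\ep u,\ep^2e,\ep b)(\ep t,x)$ and use potentials. The unknown is $U=(u,A,\psi)$, and
\begin{equation}\label{fields}
b=\nabla\times A,\quad e=\nabla\psi-\p_tA,\quad p=-d\dv e,\quad\rho=1+\ep^2p/d,\quad\omega=b-\nabla\times u.
\end{equation}
Let $D_t=\p_t+u\cdot\nabla$ and define $\cR=(\cR_1,\cR_2,\cR_3)$ by
\begin{equation}\label{res}
\begin{split}
\cR_1(U)&=D_tu+u\times b+e+\nabla p,\\
\cR_2(U)&=\ep^2\p_te-\nabla\times b-\rho u,\\
\cR_3(U)&=(u-A)|_{\{t=0,\ |x|>2\}}.
\end{split}
\end{equation}
The equation $\cR_2=0$ implies $\p_t\rho+\dv(\rho u)=0$, so $\cR_1=\cR_2=0$ gives a solution of \eqref{EM}. The equation $\cR_3=0$ confines $\omega(0)$ to $\{|x|\le2\}$.

We use the matrices $M_{ij}=\p_ju_i$, $\cB z=z\times b$, and $\cN=2M+\cB$. If $\wt e,\wt b,\wt p$ are associated to $\wt U=(\wt u,\wt A,\wt\psi)$ by \eqref{fields}, then $\cR(U+\wt U)=\cR(U)+\cL_U\wt U+\mathcal Q(\wt U)$, where
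\begin{equation}\label{lin}
\begin{split}
(\cL_U\wt U)_1&=D_t\wt u+(M+\cB)\wt u+u\times\wt b+\wt e+\nabla\wt p,\\
(\cL_U\wt U)_2&=\ep^2(\p_t\wt e+u\dv\wt e)-\nabla\times\wt b-\rho\wt u,\qquad(\cL_U\wt U)_3=\cR_3(\wt U),\\
\mathcal Q(\wt U)&=(\wt u\cdot\nabla\wt u+\wt u\times\wt b,\ -\ep^2\wt p\,\wt u/d,\ 0).
\end{split}
\end{equation}

\subsection{Main notations and definitions} The constants $T_0,\ep_0\in(0,1)$ are small and depend only on $d$. We always assume $\ep\le\ep_0$ and $T\in[T_0/2,T_0]$. \emph{No constant below depends on $\ep$.} We fix a smooth radial function $\chi:\R^3\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

Let $\Omega_T=[0,T]\times\R^3$. We write $\p$ for space-time derivatives and $\|\cdot\|_s$ for the norm of $H^s(\Omega_T)$, or of $H^s(\{|x|>2\})$ in the case of $\cR_3$. A \emph{state} is a triple $U\in H^\infty(\Omega_T)$ with $u,A$ odd and $\psi$ even in $x$. In particular $u(t,0)=0$. A \emph{solution} is a state with $\cR(U)=0$.

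Let $\Lip(U)$ be the supremum of the Lipschitz constants of the flow maps of $u$ between any two times, in either order. With $\varpi(x)=1+|x|^{-1/8}$, set
\begin{equation}\label{gauge}
[U]=\max\Big\{\|u\|_{L^\infty},\ \|(e,b,p)\|_{C^1(\Omega_T)},\ \|M/\varpi\|_{L^\infty},\ \sup_{\Omega_T}\sup_{|\xi|\le1}\xi\cdot\nabla^2p\,\xi\Big\}.
\end{equation}
This quantity is subadditive. It controls $\nabla^2p$ only from above.

Given a parameter $K\ge4$, we write $F\preceq G$ if $F\le K^CG$. The exponent $C$ may depend on $d$, on the orders of differentiation or expansion involved, and on the exponents in the hypotheses. The constants in $\lesssim$ and $O(\cdot)$ do not depend on $K$.

Given functions $M(t)$ and $b(t)$, a \emph{ray} is a pair $(m(t),a(t))$ of nonzero vectors satisfying, for some scalar $\lambda(t)$,
\begin{equation}\label{ray}
\dot m=-M^Tm,\qquad\dot a+(M+\cB)a=\lambda m,\qquad m\cdot a=0.
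\end{equation}
Then $\lambda|m|^2=m\cdot\cN a$. We attach to the ray the numbers
\begin{equation}\label{par}
h=|m||a|,\qquad\nu=\frac{m\cdot\cN a}{|m||a|},\qquad\beta=\frac{|\det(m,a,\cN a)|}{2|a|\,m\cdot\cN a}.
\end{equation}
In the next definition $(c_s)$ is the sequence given by Proposition \ref{NM}, which depends only on $d$, and $a\otimes m=am^T$.

\begin{definition}\label{Adm}
Let $\log^{10}K\le L\le K^{1/200}$, $t_0\ge T_0/2$, and $T=t_0+L^{-90}\le T_0$. We call $(U,K,L,t_0)$ admissible if $U$ is a solution on $\Omega_T$ and the following hold.

(a) $[U]\le1-1/K$, $\Lip(U)\le K$, and $\|U\|_s\le K^{c_s}$ for every $s$.

(b) For $|t-t_0|\le L^{-90}$ there are $M^0(t),b^0(t)$, and a ray $(m^0,a^0)$ for them, such that
\begin{gather*}
|M^0|+|\dot M^0|+|b^0|+|\dot b^0|\le L,\qquad|\nabla^2p(t,0)|\le L^{202},\\
|M(t,0)-M^0-a^0\otimes m^0|+|b(t,0)-b^0|\le L^{-200}.
\end{gather*}
At $t=t_0$ this ray satisfies
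\begin{equation}\label{geo}
h=L^{200},\qquad\nu\ge1/L,\qquad1/4\le\beta\log^6K\le1.
\end{equation}
\end{definition}

\subsection{The main iteration proposition} Let
\begin{equation*}
K'=K^{\log K},\qquad L'=K^{c_{10}+1}.
\end{equation*}

\begin{proposition}\label{Iter}
For every $N\ge30$ there is $K_*(N)$ such that the following hold for $K\ge K_*(N)$.

(i) There is an admissible $(U',K',L',T_0/2)$.

(ii) If $(U,K,L,t_0)$ is admissible, there is an admissible $(U',K',L',t_0')$ with $t_0<t_0'<T'\le T$ such that, with $\Omega'=\Omega_{T'}\cap\{t<t_0\text{ or }|x|>1/K\}$,
\begin{equation}\label{incr}
\|U'-U\|_{H^N(\Omega')}+\|u'-u\|_{C^{1-1/N}(\Omega_{T'})}+\|(e',b',p')-(e,b,p)\|_{C^{1,1-1/N}(\Omega_{T'})}\le\frac1K.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
{\bf Step 1.} We may assume that $K_*(N)$ increases to infinity. Let $K_0=K_*(30)$, $K_{j+1}=K_j^{\log K_j}$, and let $N_j$ be the largest $N$ with $K_*(N)\le K_j$. Then $N_j\to\infty$. Proposition \ref{Iter} gives admissible $(U_j,K_j,L_j,t_j)$, $j\ge1$, with $t_j\uparrow t_*\in[T_0/2,T_0]$.

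By \eqref{incr}, the sequence converges in $H^\infty(\Omega_t)$ for each $t<t_*$, and smoothly up to $t_*$ away from $x=0$. The limit $U$ satisfies $\cR(U)=0$ and $|u|\le1$. The numbers $K_j$ do not depend on $\ep$. Hence $U$ is bounded in each $H^s(\Omega_{T_0/2})$ uniformly in $\ep$. Likewise $u$ is bounded in $C^\alpha(\Omega_{t_*})$, and $(e,b,p)$ in $C^{1,\alpha}(\Omega_{t_*})$, for each $\alpha<1$. The continuity equation then bounds $\dv u$ in $C^\alpha$.

Since $m^0\perp a^0$, the linear field $(a^0\otimes m^0)x$ has curl of length $|m^0||a^0|$. Also $\|U-U_j\|_{H^{30}(\Omega_{t_j})}\le1$. Therefore
\[|\omega(t_j,0)|\ge L_j^{200}-CL_j\to\infty.\]

{\bf Step 2.} We prove spatial decay. The vorticity $\omega$ is supported in $\{|x|\le3\}$, because its support moves with $u$. With $\Xi=\ep^2(\p_te+u\dv e)$, the equations give
\begin{equation}\label{screen}
(1-\Delta)b=\omega+\nabla\times\Xi,\qquad u=\Xi-\nabla\times b,\qquad(1-d\nabla\dv)e=-D_tu-u\times b.
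\end{equation}
Let $\mathsf w=\min(\langle x\rangle,1/\ep)$. The operators $(1-\Delta)^{-1}$ and $(1-d\Delta)^{-1}$ have exponentially decaying kernels, so they are bounded for the norms $\|\mathsf w^l\cdot\|_{L^2}$, uniformly in $\ep$. Moreover $(1-d\nabla\dv)^{-1}=1+d\nabla\dv(1-d\Delta)^{-1}$.

Suppose that $\mathsf w^l\p^\alpha(u,e,b)$ is uniformly bounded in $L^2(\Omega_{T_0/2})$ for each $\alpha$. Then so is $\mathsf w^{l+1}\p^\alpha\Xi$. By \eqref{screen} the bound with $l+1$ follows for $b$, then for $u$, then for $e$. It therefore holds for all $l$.

{\bf Step 3.} Let $\mathcal U=(n,v,E,B)$ be the corresponding solution of \eqref{EM} on $[0,T_\ep)$, where $T_\ep=t_*/\ep$. If $\varphi$ is constant on $\{|x|\le2\}$, the data
\[\mathcal U_0^\varphi=\big(-\dv(\varphi E_0),\ \varphi v_0,\ \varphi E_0,\ \varphi Y_0+\nabla\times(\varphi v_0)\big)\]
satisfy the constraints. Take $\varphi_1=\chi(\ep x/8)$ and $\varphi_2=\varphi_1-\chi(\ep x)$. By Step 2, $\mathcal U_0^{\varphi_1}$ satisfies \eqref{small}, and $\mathcal U_0^{\varphi_2}=O(\ep^2)$ in each $H^s$.

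The standard energy estimate gives a solution $\mathcal U^{\rm ext}$ on $[0,1/\ep]$ with data $\mathcal U_0^{\varphi_2}$, of size $O(\ep^2)$ in each $H^s$. All propagation speeds of $\mathcal U$ and $\mathcal U^{\rm ext}$ are less than $2$, so the two agree for $4<\ep|x|<6$. The function equal to $\mathcal U$ for $\ep|x|\le5$ and to $\mathcal U^{\rm ext}$ elsewhere is a solution with data $\mathcal U_0^{\varphi_1}$. It has all the stated properties.
\end{proof}

\section{Some lemmas}\label{Lem}

Let $X(t,y)$ be the flow of $u$, normalized to be the identity at some fixed time.

\begin{lemma}\label{Flow}
(i) Let $\mu\ge1$. If $\Lip(U)\preceq1$ and $|\p^\alpha(u,M)|\preceq\mu^{|\alpha|}$ for all $\alpha$, then $|\p^\alpha\nabla X|+|\p^\alpha\nabla X^{-1}|\preceq\mu^{|\alpha|}$ for all $\alpha$.

(ii) The flow of $u+\wt u$ is $X\circ\widehat X$, where $\widehat X$ is the flow of $\widehat u=(\nabla X)^{-1}\wt u\circ X$. If $\Lip(U)\le K$, $\|u\|_{C^2}\le K$, and $\|\wt u\|_{C^1}\le K^{-7}$, then $\Lip(U+\wt U)\le2K$.
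\end{lemma}

\begin{proof}
The equation $\p_t\nabla X=(M\circ X)\nabla X$ has propagator bounded by $\Lip(U)$. Differentiation in $y$ and the Duhamel formula bound the spatial derivatives inductively. The inverse is also a flow map. Time derivatives follow from the equation and from $D_tX^{-1}=0$. This proves (i).

The first claim in (ii) is the chain rule. For the second, the Duhamel formula gives $|\nabla^2X|\le K^4$, so $|\nabla\widehat u|\le2/K$ and $|\nabla\widehat X|\le2$. The normalization time is arbitrary.
\end{proof}

Let $\Q=\nabla\Delta^{-1}\dv$ and $\P=1-\Q$. Let $\Q_\rho$ be the orthogonal projection of $L^2(\rho\,dx)$ onto gradients, and $\P_\rho=1-\Q_\rho$. Thus $\dv(\rho\P_\rho F)=0$. In the next lemma $\|\cdot\|$ is the norm of $L^2(\R^3)$.

\begin{lemma}\label{Wt}
Assume $[U]\le3$. Then $|u|\lesssim|x|\varpi$, $|u|\varpi\lesssim1$, and
\begin{equation}\label{hardy}
\|\varpi^2F\|\lesssim\|F\|_{H^1},\qquad\|F\|_{H^{-1}}\lesssim\|\varpi^{-2}F\|,\qquad\|\varpi F\|^2\le\|F\|\,\|\varpi^2F\|.
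\end{equation}
The projections $\Q$ and $\Q_\rho$ are uniformly bounded for the norm $\|\varpi^{-2}\cdot\|$, and
\begin{equation}\label{dQ}
\p(\Q_\rho F)=\Q_\rho\big(\p F+\rho^{-1}\p\rho\,\P_\rho F\big).
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $u$ follow from $u(t,0)=0$. The bounds \eqref{hardy} follow from Hardy's inequality, duality, and Cauchy--Schwarz. The weight $\varpi^{-4}\approx\min(|x|^{1/2},1)$ belongs to the class $A_2$, so $\Q$ is bounded \cite[Chapter V]{St}. The bound for $\Q_\rho$ follows from $\Q_\rho F=\Q(\rho F-(\rho-1)\Q_\rho F)$ and $|\rho-1|\lesssim\ep^2$. To get \eqref{dQ}, differentiate $\dv(\rho\P_\rho F)=0$.
\end{proof}

\begin{lemma}\label{Jac}
Let $\mathsf H=-(D_tM+M^2+\cB M)$. If $\zeta=D_t\xi-M\xi$, then
\[D_t\zeta+(M+\cB)\zeta=D_t^2\xi+\cB D_t\xi+\mathsf H\xi.\]
If $[U]\le3$ and $|\nabla\cR_1|\le2$, then $|\mathsf H-\nabla^2p|\lesssim1$. In particular $\xi\cdot\mathsf H\xi\le C|\xi|^2$.
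\end{lemma}

\begin{proof}
The identity follows by expanding. Differentiating the definition of $\cR_1$ gives $\mathsf H\xi=\nabla^2p\,\xi+\xi\cdot\nabla e+u\times(\xi\cdot\nabla b)-\xi\cdot\nabla\cR_1$.
\end{proof}

\section{Energy estimates}\label{Ene}

In this section $\mu\ge1$, and $U$ is a state satisfying
\begin{equation}\label{hyp}
\cR_2(U)=0,\quad[U]\le2,\quad\|\cR_1(U)\|_{C^1}\le1,\quad\Lip(U)\preceq1,\quad\|U\|_{s+20}\preceq\mu^s\ \ (s\ge0).
\end{equation}
We extend $(A,\psi)$ to negative times by an extension operator in $t$ that is bounded on every $H^s$, and we define $u$ there by $\cR_2=0$. We work on $I=[t_-,T]$, where $t_-=-K^{-C}$ and $C$ is large. On $I$ we still have $[U]\le3$, $\|\cR_1\|_{C^1}\le2$, and $\Lip(U)\preceq1$. Hence $|\p u|+|\omega|\lesssim\varpi$.

Every coefficient $\mathsf c$ below is built from $1/\rho$, $\nabla X^{\pm1}$, and derivatives of $U$ of order at most $10$. By Lemma \ref{Flow} it satisfies $|\p^\alpha\mathsf c|\preceq\mu^{|\alpha|}$.

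\subsection{The dispersive component} Consider the system
\begin{equation}\label{fast}
\begin{cases}
\p_tz+\nabla(u\cdot z)+\ep^{-1}(\mathsf e+d\nabla\sigma)=f,&\quad\sigma=-\dv\mathsf e,\\
\p_t\mathsf e-u\sigma-\ep^{-1}(\nabla\times\mathsf b+\rho z)=J,&\quad\mathsf b=\nabla\times z,
\end{cases}
\end{equation}
with zero data at $t_-$. It implies
\begin{equation}\label{fast2}
\p_t\sigma+\dv(u\sigma)+\ep^{-1}\dv(\rho z)=-\dv J,\qquad\p_t\mathsf b+\ep^{-1}\nabla\times\mathsf e=\nabla\times f.
\end{equation}
Write $\nabla(u\cdot z)=u\cdot\nabla z+M^Tz+u\times\mathsf b$. Then the four evolution equations form a symmetrizable hyperbolic system for $\cZ=(z,\mathsf e,\sigma,\mathsf b)$, which propagates the two constraints. It has a unique solution in $C(I:L^2)$ if $f,\nabla\times f,J,\dv J\in L^2$. In this subsection $\|\cdot\|$ is the norm of $L^2(\R^3)$.

\begin{proposition}\label{Disp}
Let $\cS=\|\varpi^{-2}f\|+\|(\nabla\times f,J,\dv J)\|$. For $t\in I$,
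\begin{equation}\label{LE}
\|\cZ(t)\|^2+\int_{t_-}^t\|\varpi^2(z,\sigma)\|^2\,dt'\lesssim\int_{t_-}^t\cS^2\,dt'.
\end{equation}
\end{proposition}

\begin{proof}
By density we may assume that the sources are smooth.

{\bf Step 1.} Let $\cE=\int\rho|z|^2+|\mathsf e|^2+d\sigma^2+|\mathsf b|^2\,dx$. The terms containing $\ep^{-1}$ cancel in $\dot\cE$. After integrating the transport terms by parts we get
\begin{equation}\label{en}
\dot\cE\lesssim\cE+\|\varpi(z,\sigma)\|^2+\cS\,\big(\cE^{1/2}+\|\varpi^2z\|\big).
\end{equation}

{\bf Step 2.} Write $z=\nabla\varphi+\P z$ with $\varphi\in\dot H^1$. Then $\|\P z\|_{H^1}^2\lesssim\cE$, and
\begin{align*}
\ep D_t\varphi+d\sigma&=F_1:=\Delta^{-1}\dv(\ep f-\mathsf e)-\ep u\cdot\P z,\\
\ep(\p_t\sigma+\dv(u\sigma))+\dv(\rho\nabla\varphi)&=F_2:=-\ep\dv J-\nabla\rho\cdot\P z.
\end{align*}
Lemma \ref{Wt} gives $\|\varpi^{-2}\nabla F_1\|+\|F_2\|\lesssim\cS+\cE^{1/2}$.

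Let $\mathsf g=\chi|x|^{-1/2}$ and $\cM=\mathsf g\,(x\cdot\nabla+1)$. Hardy's inequality and $|u|\lesssim|x|\varpi$ give
\[\|\cM F\|\lesssim\|\varpi^{-2}\nabla F\|,\qquad\|[D_t,\cM]F\|\lesssim\|\nabla F\|\qquad\text{for }F\in\dot H^1.\]
The two equations therefore imply
\begin{equation}\label{mor}
\frac d{dt}\,\ep\!\int\sigma\cM\varphi=\int\big(\rho\nabla\varphi\cdot\nabla\cM\varphi-d\sigma\cM\sigma\big)+O(\cE+\cS^2).
\end{equation}
Integration by parts, which leaves no contribution at $x=0$, turns the integral on the right into
\[\int\rho\,\p_i(\mathsf gx_j)\p_i\varphi\,\p_j\varphi+\big(\rho\mathsf g-\tfrac12\dv(\rho\mathsf gx)\big)|\nabla\varphi|^2-\tfrac12\dv(\rho\nabla\mathsf g)\varphi^2+d\big(\tfrac12\dv(\mathsf gx)-\mathsf g\big)\sigma^2.\]
The region $|x|\ge1$ and the terms containing $\nabla\rho$ contribute $O(\cE)$, by Hardy's inequality. For $|x|\le1$ we have $\nabla(\mathsf gx)\ge\mathsf g/2$ as a matrix, $\dv(\mathsf gx)=5\mathsf g/2$, and $\Delta\mathsf g\le0$. The integral is thus at least
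\[\frac14\int_{|x|\le1}|x|^{-1/2}\big(\rho|\nabla\varphi|^2+d\sigma^2\big)\,dx-C\cE.\]
We integrate \eqref{mor} in time and use \eqref{hardy} for $\P z$. This gives
\begin{equation}\label{mor2}
\int_{t_-}^t\|\varpi^2(z,\sigma)\|^2\lesssim\sup_{[t_-,t]}\cE+\int_{t_-}^t\cS^2.
\end{equation}

{\bf Step 3.} By \eqref{en} and \eqref{hardy}, $\dot\cE\le\kappa\|\varpi^2(z,\sigma)\|^2+C_\kappa(\cE+\cS^2)$ for every $\kappa>0$. Take $\kappa$ small, insert \eqref{mor2}, and apply Gronwall's inequality.
\end{proof}

\subsection{The vorticity component} From now until the end of subsection \ref{LinSub}, $\|\cdot\|$ is the norm of $L^2(I\times\R^3)$.

\begin{proposition}\label{Vort}
There is a linear map $G\mapsto(\zeta,\nabla q)$ on $L^2(I\times\R^3)$ such that
\begin{equation}\label{V}
D_t\zeta+(M+\cB)\zeta+\nabla q=G,\qquad\dv(\rho\zeta)=0,
\end{equation}
and $\zeta(0)$ differs by a gradient from a field $\zeta_c$ supported in $\{|x|\le2\}$. Moreover:

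(i) We have
\begin{gather}
\nabla q=\Q_\rho(G-\cN\zeta),\qquad D_t\zeta=M\zeta+\P_\rho(G-\cN\zeta),\label{V2}\\
\|\varpi^{-1}\zeta\|\lesssim T_0\|G\|,\qquad\|\varpi^{-2}(\nabla q,D_t\zeta)\|\lesssim\|G\|.\label{V3}
\end{gather}

(ii) Suppose $G=G_0+D_tG_1$ and $\|G_0\|_{L^2_tH^i_x}+\|G_1\|_{L^\infty_tH^i_x}\preceq\mu^i$ for $i\le s$. Then $\|\zeta\|_{L^\infty_tH^i_x}+\|\zeta_c\|_{H^i}\preceq\mu^i$ for $i\le s$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Consider the fields $\xi$ on $\Omega_T$ with $\xi,D_t\xi\in L^2$, $\dv(\rho\xi)=0$, and $\xi(T)=0$. The flow preserves $\rho\,dx$, so $\|\xi(t)\|_{L^2}\lesssim T^{1/2}\|D_t\xi\|_{L^2(\Omega_T)}$. On this space define
\[\mathfrak a(\xi,\xi')=\int_{\Omega_T}\rho\,\big(D_t\xi\cdot D_t\xi'-\cB D_t\xi\cdot\xi'-\mathsf H\xi\cdot\xi'\big)+\int_{t=0}\rho(1-\chi)M\xi\cdot\xi'.\]
The matrices $\cB$ and $(1-\chi)M$ are uniformly bounded. By Lemma \ref{Jac}, $\mathfrak a(\xi,\xi)\ge\frac12\int\rho|D_t\xi|^2$ if $T_0$ is small.

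The Lax--Milgram theorem gives a unique $\xi$ with $\mathfrak a(\xi,\xi')=-\int_{\Omega_T}\rho G\cdot\xi'$ for all $\xi'$. It satisfies $\|(\xi,D_t\xi)\|_{L^2(\Omega_T)}\lesssim T_0\|G\|$. Set $\zeta=D_t\xi-M\xi$. The first bound in \eqref{V3} holds on $\Omega_T$.

{\bf Step 2.} Normalize $X(0,y)=y$, and write $\xi\circ X=\Theta\eta$ with $\Theta=\nabla X/\rho(0,y)$. By Piola's identity the constraint becomes $\dv_y\eta=0$. Also $\zeta\circ X=\Theta\dot\eta$ and $(D_t\zeta-M\zeta)\circ X=\Theta\ddot\eta$. Test fields vanishing at $t=0$ give, by Lemma \ref{Jac},
\begin{equation}\label{ode}
\mathsf A\ddot\eta=\P(\nabla X)^T\big(G\circ X-(\cN\circ X)\Theta\dot\eta\big),\qquad\mathsf A=\P(\nabla X)^T\Theta.
\end{equation}
The operator $\mathsf A$ is positive definite on divergence-free fields, and its inverse has norm $\preceq1$. Hence $\ddot\eta\in L^2$ and \eqref{V} holds on $\Omega_T$. The remaining test fields show that $D_t\xi-(1-\chi)M\xi$ is a gradient at $t=0$. We take $\zeta_c=-\chi M\xi|_{t=0}$.

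We continue $\eta$ to $[t_-,0]$ by the ordinary differential equation \eqref{ode}. Then $\sup_I\|\dot\eta\|_{L^2_y}\preceq\|G\|$, with an exponent that does not depend on $t_-$ once $|t_-|$ is small. The first bound in \eqref{V3} follows on $I$ if the exponent defining $t_-$ is large. Since $\dv\ddot\eta=0$, we have $\dv(\rho(D_t\zeta-M\zeta))=0$. This gives \eqref{V2}, and Lemma \ref{Wt} gives the second bound in \eqref{V3}.

{\bf Step 3.} In the situation of (ii), the right-hand side of the variational problem equals
\[-\int_{\Omega_T}\rho G_0\cdot\xi'+\int_{\Omega_T}\rho G_1\cdot D_t\xi'+\int_{t=0}\rho G_1\cdot\xi'.\]
In the variable $\eta$, the problem is posed on $\{\eta\in H^1_tL^2_y:\dv\eta=0,\ \eta(T)=0\}$, which is invariant under translations in $y$. It is coercive with constant $K^{-C}$, and the form contains no $y$-derivatives. Difference quotients in $y$ and induction on $i$ give $\|\eta\|_{H^1([0,T]:H^i)}\preceq\mu^i$ for $i\le s$.

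By \eqref{ode}, the function $\mathsf A\dot\eta-\P(\nabla X)^TG_1\circ X$ has a time derivative that is of order zero in $\dot\eta,G_0,G_1$. This gives $\|\dot\eta(t)\|_{H^i}\preceq\mu^i$ on $[0,T]$. Gronwall's inequality, with induction on $i$, extends the bound to $[t_-,0]$.
\end{proof}

\section{Correction of approximate solutions}\label{Cor}

\subsection{The linearized system}\label{LinSub}

\begin{proposition}\label{Inv}
Assume \eqref{hyp}. Let $F=(F_1,F_2,F_3)$ be odd, with $\|F\|_s\preceq\mu^s$ for all $s$. Then there is a state $\wt U$ with $\cL_U\wt U=F$ and $\|\wt U\|_s\preceq\mu^{s+10}$ for all $s$.
\end{proposition}

\begin{proof}
The operator $\cL_U$ commutes with reflection in the origin, so we can impose the parity at the end by averaging.

{\bf Step 1.} Extend $F_3$ to $\R^3$ and solve, in $H(\mathrm{curl})$,
\[\nabla\times\nabla\times\wt A+\rho(0)\wt A=-F_2(0)-\rho(0)F_3.\]
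This problem is coercive, and higher derivatives are bounded by differentiating it. Take $\wt A$ independent of time, $\wt\psi=0$, and $\wt u=-(F_2+\nabla\times\nabla\times\wt A)/\rho$. This solves the second and third equations. At the cost of a factor $\mu^5$ we may therefore assume $F_2=F_3=0$. We extend $F_1$ to $I$.

{\bf Step 2.} Let $\vartheta:I\to[0,1]$ vanish near $t_-$, equal $1$ for $t\ge0$, and have derivatives $\preceq1$. Given $G\in L^2$, take $(\zeta,\nabla q)$ from Proposition \ref{Vort} and put
\[z_0=-(1-\Delta)^{-1}(\rho\zeta).\]
Let $\cZ=(z,\mathsf e,\sigma,\mathsf b)$ solve \eqref{fast} with
\begin{equation}\label{src}
f=\vartheta\big[\nabla q-\p_tz_0-\nabla(u\cdot z_0)\big],\qquad J=\vartheta\,\ep p\,z_0/d.
\end{equation}
We have
\begin{equation}\label{dz0}
-\p_tz_0=(1-\Delta)^{-1}\big[\rho D_t\zeta-\p_i(\rho u_i\zeta)\big].
\end{equation}
By \eqref{V3} and Lemma \ref{Wt}, $\|z_0\|_{L^2_tH^1_x}\lesssim T_0\|G\|$ and $\|\p_tz_0\|_{L^2_tH^1_x}\lesssim\|G\|$. Hence $\|\cS\|_{L^2_t}\lesssim\|G\|$.

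Proposition \ref{Disp} gives $\|z\|\lesssim T_0^{1/2}\|G\|$ and $\|\varpi^2z\|\lesssim\|G\|$. Since $|\omega|\lesssim\varpi$, \eqref{hardy} yields
\[\|(z_0+z)\times\omega\|\lesssim T_0^{1/4}\|G\|.\]
The constant depends only on $d$. For $T_0$ small we can therefore solve
\begin{equation}\label{fix}
G+(z_0+z)\times\omega=F_1,\qquad\|G\|\le2\|F_1\|.
\end{equation}

{\bf Step 3.} Write $\Psi\in\cO_s$ if $\|\p^\alpha\Psi\|\preceq\mu^{|\alpha|}$ for $|\alpha|\le s$. We prove by induction that
\begin{equation}\label{ind}
\zeta\in\cO_s,\qquad\|\p^\alpha\cZ\|_{L^\infty_tL^2_x}\preceq\mu^{|\alpha|}\quad\text{for }|\alpha|\le s.
\end{equation}
The case $s=0$ is known. Assume \eqref{ind}, so that $G\in\cO_s$ as well.

We first gain a spatial derivative on $\zeta$. By \eqref{fast2} and the continuity equation,
\[(1-\Delta)z=z+\nabla\times\mathsf b-\nabla\dv z,\qquad\dv z=-\ep D_t(\sigma/\rho)-\rho^{-1}(z\cdot\nabla\rho+\ep\dv J).\]
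The commutator $[D_t,\nabla(1-\Delta)^{-1}]$ gains one spatial derivative, because $[D_t,\nabla]=-M^T\nabla$ and $[D_t,(1-\Delta)^{-1}]=(1-\Delta)^{-1}[D_t,\Delta](1-\Delta)^{-1}$. Therefore $z=D_t\Psi+z'$, where $\Psi=\ep\nabla(1-\Delta)^{-1}(\sigma/\rho)$ and
\[\|\Psi\|_{L^\infty_tH^i_x}+\|(z',z_0)\|_{L^2_tH^i_x}\preceq\mu^i\qquad\text{for }i\le s+1.\]
By \eqref{fix}, Proposition \ref{Vort} (ii) applies at order $s+1$, with $G_1=-\Psi\times\omega$. This bounds the spatial derivatives of $\zeta$ of order $s+1$. The other derivatives of that order follow, by induction on the number of time derivatives, from \eqref{dQ} and
\[\p_t\zeta=-u\cdot\nabla\zeta+M\zeta+\P_\rho(G-\cN\zeta).\]
Thus $\zeta\in\cO_{s+1}$.

We turn to $\cZ$. Substituting \eqref{V2}, \eqref{dz0}, and \eqref{fix} into \eqref{src} gives
\[f=f'+\mathcal Tz,\qquad\mathcal Tz=-\vartheta\big[\Q_\rho+(1-\Delta)^{-1}\rho\P_\rho\big](z\times\omega),\]
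where $f',\nabla\times f',J,\dv J\in\cO_{s+1}$. Both $\mathcal T$ and $\nabla\times\mathcal T$ are operators of order zero, smooth in $t$. All the sources vanish near $t_-$. Linear hyperbolic theory therefore gives $\p^\alpha\cZ\in C(I:L^2)$ for $|\alpha|=s+1$.

The function $\p^\alpha\cZ$ solves \eqref{fast} with zero data and with sources
\[\p^\alpha f-\nabla([\p^\alpha,u]\cdot z),\qquad\p^\alpha J+[\p^\alpha,u]\sigma+\ep d^{-1}[\p^\alpha,p]z.\]
Since $|\p u|+|\omega|\lesssim\varpi$ and $|\p p|\lesssim1$, the corresponding quantity $\cS$ satisfies
\[\cS\le C_s\sum_{|\alpha'|=s+1}\|\varpi\,\p^{\alpha'}(z,\sigma)\|_{L^2_x}+\cS',\qquad\|\cS'\|_{L^2_t}\preceq\mu^{s+1}.\]
Here $C_s$ does not depend on $K$. We sum \eqref{LE} over $\alpha$, absorb the first term using the last inequality in \eqref{hardy}, and apply Gronwall's inequality. This proves \eqref{ind} for $s+1$.

{\bf Step 4.} On $[0,T]$ set
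\[\wt u=\zeta+z_0+z,\qquad\wt e=\mathsf e/\ep,\qquad\wt\psi=0,\qquad\wt A=\wt u(0)-\zeta_c-\int_0^t\wt e\,dt'.\]
Then $\cR_3(\wt U)=0$. With $\bar z=z_0+z$, the first equation in \eqref{fast} reads
\begin{equation}\label{zb}
\p_t\bar z+\nabla(u\cdot\bar z)+(1-d\nabla\dv)\wt e=\nabla q.
\end{equation}
Taking its curl shows that $\wt b=\nabla\times\bar z$, since this holds at $t=0$. We have the identity
\[D_t\bar z+(M+\cB)\bar z+u\times(\nabla\times\bar z)=\p_t\bar z+\nabla(u\cdot\bar z)+\bar z\times\omega.\]
Together with \eqref{V} and \eqref{zb} it gives $(\cL_U\wt U)_1=G+\bar z\times\omega=F_1$. As $\dv z_0=0$, the second equation in \eqref{fast} gives
\[(\cL_U\wt U)_2=(\rho-1)z_0+\Delta z_0-\rho z_0-\rho\zeta=0.\]
Finally, solving \eqref{zb} for $\wt e$ gives $\|\wt e\|_s\preceq\mu^{s+1}$, with no factor $\ep^{-1}$. The stated bounds follow.
\end{proof}

\subsection{The nonlinear system}

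\begin{proposition}\label{NM}
There is a positive sequence $(c_s)$ with the following property. For each $N\ge30$ there is an integer $r=r(N)\ge N$ such that, if $\delta$ is small depending on $N$, and $U$ is a state with
\[[U]\le1,\qquad\|U\|_r+\Lip(U)\le\delta^{-1/r},\qquad\|\cR(U)\|_0\le\delta,\]
then there is a solution $U'$ with $\|U'-U\|_N\le\delta^{2/3}$ and $\|U'\|_s\le\delta^{-c_s}$ for every $s$.
\end{proposition}

\begin{proof}
Let $S_\mu$ be extension to $\R^4$ followed by a radial Fourier cutoff at frequency $\mu$. Then
\[\|S_\mu W\|_{s+s'}\lesssim\mu^{s'}\|W\|_s,\qquad\|(1-S_\mu)W\|_s\lesssim\mu^{-s'}\|W\|_{s+s'}.\]
Put $R=100N$, $K=\delta^{-1/r}$ with $r\ge3R$, $\mu_0=\delta^{-1/R}$, and $\mu_{i+1}=\mu_i^{3/2}$. Starting from $W_0=U$, define
\[U_i=S_{\mu_i}W_i,\qquad U_i^\flat=U_i+(\cR_2(U_i)/\rho_i,0,0),\qquad W_{i+1}=U_i^\flat+\wt U_i.\]
Here $\cR_2(U_i^\flat)=0$, and $\wt U_i$ solves $\cL_{U_i^\flat}\wt U_i=-\cR(U_i^\flat)$. Let $\delta_i=\|\cR(U_i)\|_0$. We show by induction that
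\begin{equation}\label{nm0}
\delta_i\le2\mu_i^{-R},\qquad\|W_i-U\|_N+\|U_i-U\|_N\le\delta^{3/4}.
\end{equation}
This holds for $i=0$, since $\|U_0-U\|_N\le\delta^2$.

Assume \eqref{nm0}. Then $\|U_i\|_{s+30}+\|\cR(U_i)\|_{s+25}\preceq\mu_i^s$. Interpolation between the orders $0$ and $10s$ gives $\|\cR(U_i)\|_s\preceq\delta_i^{0.9}\mu_i^s$. Hence $\|\cR(U_i^\flat)\|_s\preceq\delta_i^{0.9}\mu_i^{s+1}$. For $r$ large, $U_i^\flat$ satisfies \eqref{hyp} with $\mu=\mu_i$; the bound on its flow comes from Lemma \ref{Flow} (ii).

We apply Proposition \ref{Inv} after normalizing the right-hand side. It gives $\|\wt U_i\|_s\preceq\delta_i^{0.9}\mu_i^{s+11}$, and so $\|W_{i+1}\|_s\preceq\mu_i^s$. Also $\cR(W_{i+1})=\mathcal Q(\wt U_i)$. Thus, for all $s$ and $\Lambda$,
\begin{equation}\label{nm1}
\|W_{i+1}-U_i\|_s\preceq\delta_i^{0.9}\mu_i^{s+11},\quad\|U_{i+1}-W_{i+1}\|_s\preceq\mu_i^{-\Lambda},\quad\delta_{i+1}\preceq\delta_i^{1.8}\mu_i^{30}+\mu_i^{-\Lambda}.
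\end{equation}
The exponents of $K$ here do not depend on $i,N,r$, and the one multiplying $\delta_i^{1.8}$ does not depend on $\Lambda$. Choose $r$ so large that these powers of $K$, for $s=N$ and $\Lambda=2R$, are at most $\mu_0$. Then $\delta_{i+1}\le\mu_{i+1}^{-R}$, and the two increments are at most $\mu_i^{-0.8R}$ in $H^N$. This closes the induction.

Now fix any $\Lambda$, and write $\delta_i=\mu_i^{-R_i}$. Since $K\le\mu_0$, \eqref{nm1} gives $\delta_{i+1}\le\delta_i^{1.7}+\frac12\mu_{i+1}^{-\Lambda}$ for all $i$ beyond an index that depends only on $\Lambda$. For these $i$ we have $R_{i+1}\ge\min(1.1R_i,\Lambda)$. Hence for each $s$ there is $i(s)$, independent of $N$ and $\delta$, such that $\|U_{i+1}-U_i\|_s\le\mu_i^{-1}$ for $i\ge i(s)$.

The limit $U'$ is therefore a solution, and $\|U'\|_s\le\|U_{i(s)}\|_s+1\le\delta^{-c_s}$.
\end{proof}

\section{Construction of the next solution, I: amplification}\label{Amp}

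In the last two sections we prove both parts of Proposition \ref{Iter}. We assume that $K$ is large, and $o(1)$ refers to $K\to\infty$.

For part (i) we need a starting solution. Let $\mathbf i,\mathbf j$ be the first two coordinate vectors, and set
\[A=\kappa\chi(x)x_2^3\,\mathbf i/6,\qquad u=-\nabla\times\nabla\times A,\qquad\psi=0.\]
Then $\cR_2=\cR_3=0$ and $\cR_1=O(\kappa^2)$. Near the origin $u=\kappa x_2\mathbf i$ and $b=O(\kappa|x|^2)$. Fix a small $\kappa>0$ depending only on $d$. Proposition \ref{NM} gives a solution $U$ on $\Omega_{T_0}$ within $O(\kappa^{4/3})$ of this state in $H^{30}$. It satisfies Definition \ref{Adm} (a) for all large $K$. In part (i) we use this $U$ and put $t_0=t_0'=T_0/2$.

In both cases we normalize $X(t_0,y)=y$. Given a unit vector $\n$, define
\[\phi(t,X(t,y))=\n\cdot y,\qquad m=\nabla\phi.\]
Then $D_t\phi=0$, $D_tm=-M^Tm$, $|m|\ge1/K$, and all derivatives of $m$ are $\preceq1$. We work in the tube $\{(t,X(t,y)):|y|\le\ell_0\}$. Here $\ell_0=K^{-C}$ is so small that $M,b,\nabla^2p$ differ in the tube from their values at $(t,0)$ by at most $1/K$.

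For a positive function $g(t)$, we write $F\in\mathcal G$ if $|\p^\alpha F|\preceq g(t)$ in the tube for every $\alpha$.

\begin{proposition}\label{Wave}
There are $t_0'$, $\n$, and $g:[0,T']\to(0,1]$, where $T'=t_0'+(L')^{-90}\le T$, with the following properties.

(1) There is an even field $a\in\mathcal G$ such that $(m,a)$ is a ray along each trajectory in the tube, with $\lambda|m|^2\ge-K^{-3}$. At $(t_0',0)$ it satisfies \eqref{geo} with $K',L'$ in place of $K,L$.

(2) The problem
\begin{equation}\label{forced}
D_tw+(M+\cB)w=\lambda m+F,\qquad m\cdot w=0,
\end{equation}
has a linear solution operator $F\mapsto(w,\lambda)$ that acts separately on each trajectory, commutes with $x\mapsto-x$, and preserves $\mathcal G$.

(3) In part (ii), $t_0'>t_0$ and $g\le1/K'$ on $[0,t_0]$.
\end{proposition}

\begin{proof}
In part (i) take $g=1$. In the tube $M,b=O(\kappa)$ and $\cN=2\kappa\,\mathbf i\otimes\mathbf j+O(\kappa^{4/3})$. Choose $\n\perp\mathbf j$ at the angle $\arctan(\log^{-6}K')$ from the projection of $\cN(t_0,0)\mathbf j$ on $\mathbf j^\perp$. Let $a(t_0)=(L')^{200}\mathbf j$. The directions of $m$ and $a$ stay close to $\mathbf i$ and $\mathbf j$, so $\lambda>0$. At $(t_0,0)$ we have $\nu\approx\kappa$ and $\beta=\frac12\log^{-6}K'$. For (2), solve with $w(t_0)=0$; the propagator is bounded.

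We turn to part (ii). Let $h,\nu,\beta$ be the numbers in \eqref{geo}, so $1/L\le\nu\le3L$. Put
\[\gamma=\sqrt{\nu h},\qquad\iota=\sqrt{\nu/h},\qquad\tau=\gamma(t-t_0),\qquad\vs=\sqrt\beta\,\tau,\qquad D=1+\vs^4.\]
Then $L^{99}\le\gamma\le L^{101}$ and $\iota\le L^{-99}$. Define $t_0'$ by
\[\vs(t_0')=\log^3K'=\log^6K.\]
We have $\tau(T')\le\tau(t_0')+1\le L$. For $-1\le\tau\le L$ we have $|t-t_0|\le L^{-98}$, so $T'\le T$.

{\bf Step 1: the reduced system.} Let $\n_1=m^0/|m^0|$, $\n_2=a^0/|a^0|$, and $\n_3=\pm\n_1\times\n_2$. Subscripts denote components in this moving frame. We choose the sign so that, at $t_0$, $\cN^0_{12}=\nu$ and $\cN^0_{32}=2\nu\beta$. We take $\n=\n_3(t_0)$. By \eqref{ray},
\[\dot\n_i=O(L),\qquad\dot\n_2=M^0_{12}\n_1-(M^0+\cB^0)_{32}\n_3.\]
For $-1\le\tau\le L$ it follows that $\cN^0_{ij}$ varies by $O(\nu L^{-95})$. In the tube we have
\[M=M^0+h(t)\,\n_2\otimes\n_1+O(L^{-200}),\qquad b=b^0+O(L^{-200}),\qquad h(t)=h\,(1+O(L^{-97})).\]
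Any ray along a trajectory in the tube therefore satisfies
\begin{align*}
\dot m_1&=-h(t)m_2+O(L|m|),\qquad\dot m_3=O(L|m|),\\
\dot m_2&=-\cN^0_{32}m_3+O(L|m_2|+L^{-200}|m|),\\
\dot a_1&=-\cN^0_{12}a_2+\lambda m_1+O(L|a_1|+L|a_3|+L^{-200}|a|),\\
\dot a_2&=-h(t)a_1+\lambda m_2+O(L|a|).
\end{align*}

Write $m=(P,\iota Q,R)$ and $a=(-\iota W,V,\iota W_3)$. Then
\[\p_\tau(P,Q,R)=(-Q,-2\beta R,0)+O(L^{-95})|(P,Q,R)|,\qquad(P,Q,R)|_{\tau=0}=(0,0,1).\]
The unperturbed propagator is $O(L^2)$, so
\begin{equation}\label{PQR}
(P,Q,R)=(\vs^2,-2\sqrt\beta\,\vs,1)+O(L^{-90}).
\end{equation}
Orthogonality gives $W_3=(PW-QV)/R$. Moreover
\[\nu^{-1}\big((\cN a)_1,\iota(\cN a)_2,(\cN a)_3\big)=(V,-2W,2\beta V)+O(L^{-90})|(V,W)|.\]
It follows that
\begin{align}
m\cdot\cN a&=\nu\big[(\vs^2+2\beta)V+4\sqrt\beta\,\vs W+O(L^{-80})|(V,W)|\big],\label{mNa}\\
\det(m,a,\cN a)&=\pm\nu\big[2DW^2+4\sqrt\beta\,\vs^3VW-(1-2\beta\vs^2)V^2+O(L^{-80})|(V,W)|^2\big].\label{det}
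\end{align}
We insert $\lambda=m\cdot\cN a/|m|^2$ in the equations for $a_1,a_2$. Up to errors $O(L^{-70})|(V,W)|$ they become
\[\p_\tau V=W,\qquad\p_\tau(DW)=(1-2\beta\vs^2)V.\]
Set
\[\Sigma=\int_0^\tau D^{-1/2}d\tau',\qquad Z_1=D^{1/4}V,\qquad Z_2=D^{3/4}W+\sqrt\beta\,\vs^3D^{-1/4}V.\]
Then $\p_\Sigma Z_1=Z_2$ and $\p_\Sigma Z_2=(1+\beta\vs^2/D)Z_1$, up to errors $O(L^{-60})|Z|$. Since $\beta\ge1/L$,
\begin{equation}\label{Zeq}
\p_\Sigma Z=(Z_2,Z_1)+O(\beta)|Z|,\qquad0\le\Sigma\le2\beta^{-1/2}\quad\text{for }\tau\geq0.
\end{equation}
By the Duhamel formula, the propagator from $\Sigma'$ to $\Sigma\ge\Sigma'\ge0$ is $O(e^{\Sigma-\Sigma'})$, and
\begin{equation}\label{Zsol}
Z=e^\Sigma\Big[\frac{Z_1(0)+Z_2(0)}2\,(1,1)+O\big(\sqrt\beta+e^{-2\Sigma}\big)|Z(0)|\Big].
\end{equation}

Define $g(t)=e^{\Sigma(t)-\Sigma(T')}$ for $t\ge t_0$, and $g(t)=g(t_0)$ for $t\le t_0$. Integration over $1/2\le\vs\le1$ shows that
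\begin{equation}\label{gsmall}
g\le\exp(-\tfrac13\log^3K)\le1/K'\qquad\text{when }\vs\le1/2.
\end{equation}
This proves (3).

{\bf Step 2: the forced problem.} Along a fixed trajectory, consider the functions $\xi\in H^1(0,t_0)$ with $m\cdot\xi=0$ and $\xi(0)=0$. Let
\[\mathfrak a(\xi,\xi')=\int_0^{t_0}\dot\xi\cdot\dot\xi'-\cB\dot\xi\cdot\xi'-\mathsf H\xi\cdot\xi',\qquad\mathfrak s(\xi)=\int_0^{t_0}|\dot\xi|^2-\xi\cdot\nabla^2p\,\xi.\]
By Lemma \ref{Jac} and the smallness of $T_0$,
\begin{equation}\label{sect}
\mathfrak a(\xi,\xi)\ge\tfrac12\mathfrak s(\xi)\ge\tfrac14\int|\dot\xi|^2,\qquad|\mathfrak a(\xi,\xi')|\le2\,\mathfrak s(\xi)^{1/2}\mathfrak s(\xi')^{1/2}.
\end{equation}
Hence $\ddot\xi+\cB\dot\xi+\mathsf H\xi=\lambda m+F$ has a unique solution with a prescribed value $\xi(t_0)\perp\n$.

The substitution $\xi=(\nabla X)\eta$ changes the constraint into $\eta\perp\n$, which does not depend on $y$. We can then differentiate the variational problem in $y$, and recover time derivatives from the equation. Each derivative costs a power of $K$.

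Take $\xi(t_0)=0$ and $w=\dot\xi-M\xi$. This solves \eqref{forced} on $[0,t_0]$, where $g$ is constant, and the solution is in $\mathcal G$ there. Continue $w$ to $[t_0,T']$ by the differential equation. The vector $(\nabla X)^{-1}w\in\n^\perp$ solves a linear system whose coefficients have derivatives $\preceq1$. By Step 1, its propagator from $t'$ to $t\ge t'\ge t_0$ is $\preceq g(t)/g(t')$. Differentiation in $y$ and the Duhamel formula give $w\in\mathcal G$. Since $\lambda|m|^2=m\cdot(\cN w-F)$, this proves (2).

{\bf Step 3: the growing ray.} Now take $F=0$ and $\xi(t_0)=\n_1(t_0)$. Integration by parts gives $\mathfrak a(\xi,\xi')=\dot\xi(t_0)\cdot\xi'(t_0)$ for every $\xi'$ in our space. In particular $\dot\xi(t_0)\cdot\n_1\ge0$.

For $j=1,2$ let $\xi_j$ be $\max(1+\tau,0)$ times the projection of $\n_j(t_0)$ on $m^\perp$. For $-1\le\tau\le0$ we have $|m|\approx1$ and $|\dot m|\lesssim\gamma$, so
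\[\mathfrak s(\xi_j)\lesssim\gamma+L^{202}/\gamma\lesssim L^{103}.\]
As $\mathfrak a(\xi,\xi)=\mathfrak a(\xi,\xi_1)$, \eqref{sect} gives $\mathfrak s(\xi)\lesssim L^{103}$. Then $|\dot\xi(t_0)\cdot\n_2|=|\mathfrak a(\xi,\xi_2)|\lesssim L^{103}$.

Let $a^*=(M\xi-\dot\xi)/h$, continued as a ray up to $T'$. These bounds show that, at $t_0$,
\[V=1+o(1),\qquad W\ge-CL/\gamma.\]
Thus $Z_1(0)+Z_2(0)\ge|Z(0)|/2\ge1/4$. For $\vs\ge1/2$, \eqref{Zsol} gives
\[Z_1\gtrsim e^\Sigma,\qquad S:=Z_2/Z_1=1+O(\sqrt\beta).\]
In particular $W/V=D^{-1/2}S-\sqrt\beta\,\vs^3/D=O(1/\vs)$. Substituting in \eqref{mNa} and \eqref{det}, we find that for $\vs\ge1/2$
\begin{equation}\label{final}
\begin{split}
m\cdot\cN a^*&=\nu V(\vs^2+o(1))>0,\\
|\det(m,a^*,\cN a^*)|&=\nu V^2\big(2S^2-1+2\beta\vs^2/D+o(1)\big)=\nu V^2(1+o(1)).
\end{split}
\end{equation}
At $t_0'$ we have $|m|=(1+o(1))\vs^2$ and $|a^*|=(1+o(1))V$. The new values of the last two numbers in \eqref{par} are therefore
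\[\nu'=(1+o(1))\nu\ge1/L',\qquad\beta'=\frac{1+o(1)}{2\vs^2}=\frac{1+o(1)}{2\log^6K'}.\]

As in Step 2, $g(t_0)a^*\in\mathcal G$. At $(t_0',0)$ we have $|m||a^*|\gtrsim Z_1\gtrsim1/g(t_0)$. Hence the positive constant multiple $a$ of $a^*$ for which $|m||a|=(L')^{200}$ at $(t_0',0)$ belongs to $\mathcal G$. The lower bound on $\lambda|m|^2$ follows from \eqref{final} if $\vs\ge1/2$, and from \eqref{gsmall} otherwise. The parity statements hold because $m,M,\cB,\mathsf H$ are even.
\end{proof}

\section{Construction of the next solution, II: the oscillatory expansion}\label{Exp}

Let $r=r(N)$ be as in Proposition \ref{NM}, and let
\[k=(K')^{1/r^2}.\]
Every quantity that is $\preceq1$ is $k^{o(1)}$ as $K\to\infty$.

Fix $C_1$ such that $|m||a|+|\lambda||m|^2\le K^{C_1}$ in the tube. Choose an odd $2\pi$-periodic function $\Phi$, with derivatives $\preceq1$, such that
\begin{equation}\label{prof}
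\Phi'(0)=1,\qquad-K^{-C_1-3}\le\Phi'\le1.
\end{equation}
For $\Phi'$ one can take a narrow even bump minus its mean, suitably normalized. Put
\begin{equation}\label{lead}
\ell=\min(\ell_0/2,K^{-8C_1-30}),\qquad\chi_\ell=\chi(y/\ell),\qquad w_1=\chi_\ell\,\Phi(\theta)\,a.
\end{equation}
On the support of $\chi_\ell$ we have $|x|\le2K\ell<1/K$ and $\varpi\ge K^{C_1+3}$.

\subsection{Formal solutions} We use formal Laurent series in $k^{-1}$ whose coefficients depend on $(t,x,\theta)\in\Omega_{T'}\times\R/2\pi\mathbb Z$. Derivatives act as the commuting operators $\p+k(\p\phi)\p_\theta$, so $D_t$ produces no factor $k$. A bar denotes the mean in $\theta$, and a star denotes the remainder.

We call a series \emph{controlled} if each coefficient $F$ has the following properties: $\|\overline F\|_s\preceq1$ for all $s$; $F^*$ is supported in $\{|y|\le2\ell\}$; and $F^*$ and its $\theta$-derivatives belong to $\mathcal G$. Since $g\le1$, products and derivatives of controlled series are controlled.

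\begin{lemma}\label{Formal}
There is a controlled series $\wt U$ with $\cL_U\wt U+\mathcal Q(\wt U)=0$. It has the parity of a state under $(x,\theta)\mapsto(-x,-\theta)$. Its only term of order lower than $k^{-2}$ is the term $k^{-1}w_1$ in $\wt u$. The series $\wt e,\wt b,\wt p$ start at $k^{-2}$, and $\wt p^{\,*}=k^{-2}p_1+\cdots$, where $\p_\theta p_1=-\chi_\ell\Phi\lambda$.
\end{lemma}

\begin{proof}
We take as unknowns
\[\wt u^{\,*}=\sum_{i\ge1}k^{-i}w_i,\qquad\wt p^{\,*}=\sum_{i\ge1}k^{-i-1}p_i,\qquad\overline{\wt U}=\sum_{i\ge2}k^{-i}\overline U_i,\]
and say that $w_i,p_i,\overline U_i$ have index $i$.

{\bf Step 1.} We first eliminate the oscillating electromagnetic field. Let $\wt\rho=\ep^2\wt p/d$ and $\mathcal J=\rho\wt u+\wt\rho\,(u+\wt u)$. The operator $\Box=\ep^2\p_t^2-\Delta$ has leading part
\[k^2\big(\ep^2(u\cdot m)^2-|m|^2\big)\p_\theta^2.\]
Since $\ep|u|\le1/2$, it is invertible, order by order, on controlled series of mean zero. Its inverse gains a factor $k^{-2}$. Define
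\begin{equation}\label{pot}
\wt A^*=-\Box^{-1}\mathcal J^*,\qquad\wt\psi^*=d^{-1}\Box^{-1}\wt p^{\,*}.
\end{equation}
We will arrange that $(\p_t\wt\rho+\dv\mathcal J)^*=0$, that is,
\begin{equation}\label{cont}
\big[D_t\wt\rho+\wt\rho\dv u+\dv((\rho+\wt\rho)\wt u)\big]^*=0.
\end{equation}
Then $\dv\wt A^*=\ep^2\p_t\wt\psi^*$. Consequently $-d\dv\wt e^{\,*}=\wt p^{\,*}$ and $\ep^2\p_t\wt e^{\,*}-\nabla\times\wt b^*=\mathcal J^*$. These are the oscillating parts of the definition of $\wt p$ and of the second equation. The oscillating part of the third equation holds because of the supports.

By \eqref{pot}, the coefficients of $k^{-i}$ in $\wt e^{\,*}$ and $\wt b^*$ involve only unknowns of index less than $i$.

{\bf Step 2.} For $i=1$, both \eqref{cont} at order $k^0$ and the first equation at order $k^{-1}$ follow from \eqref{ray}. Suppose that the unknowns of index less than $i$ are known. We determine those of index $i$ in three stages.

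First, the coefficient of $k^{1-i}$ in \eqref{cont} is $\rho\,\p_\theta(m\cdot w_i)$ plus known terms of mean zero. This determines $m\cdot w_i$.

Next, since $m\cdot w_1=0$, the only term of index $i$ in the coefficient of $k^{-i}$ in $\mathcal Q(\wt U)$ is
\[(m\cdot w_i+m\cdot\overline u_i)\,\p_\theta w_1.\]
Its first part is now known, and its second part has mean zero. The mean of the equations at order $k^{-i}$ is therefore $\cL_U\overline U_i=F$, with $F$ known and $\|F\|_s\preceq1$. We solve this by Proposition \ref{Inv} with $\mu=1$.

Finally, the oscillating part of the first equation at order $k^{-i}$ is
\[D_tw_i+(M+\cB)w_i+m\,\p_\theta p_i=\text{known terms}.\]
After subtracting the known normal component of $w_i$, this is \eqref{forced} with $\theta$ as a parameter. Proposition \ref{Wave} (2) gives $w_i$ and $\p_\theta p_i$ in $\mathcal G$, with mean zero and with the required support.

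Each of these operations preserves the parity.
\end{proof}

\subsection{Proof of Proposition \ref{Iter}} Truncate the series $\wt U$ after the order $k^{-r^2-10}$ and evaluate it at $\theta=k\phi$. The result, still denoted by $\wt U$, is a state. Since $\cR$ is quadratic and of third order,
\begin{equation}\label{app}
\|\cR(U+\wt U)\|_0\preceq k^{-r^2-1},\qquad\|U+\wt U\|_r\preceq k^{r-1}.
\end{equation}

{\bf Step 1: pointwise bounds.} By Lemma \ref{Formal}, uniformly on $\Omega_{T'}$,
\begin{equation}\label{pt}
\begin{gathered}
\nabla\wt u=\chi_\ell\Phi'\,a\otimes m+O(k^{-1/2}),\qquad\nabla^2\wt p=-\chi_\ell\Phi'\lambda\,m\otimes m+O(k^{-1/2}),\\
\|\wt u\|_{L^\infty}+\|(\wt e,\wt b,\wt p)\|_{C^1}=O(k^{-1/2}).
\end{gathered}
\end{equation}
The main term of $\nabla\wt u$ is at most $K^{-3}\varpi$ in norm, by the choice of $\ell$. Also $-\chi_\ell\Phi'\lambda|m|^2\le K^{-3}$. This follows from \eqref{prof} where $\lambda\ge0$, and from Proposition \ref{Wave} (1) where $\lambda<0$. Hence
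\begin{equation}\label{gau}
[U+\wt U]\le1-K^{-1}+2K^{-3}.
\end{equation}

{\bf Step 2: the flow.} The field $\widehat u$ in Lemma \ref{Flow} (ii) has the form
\[\widehat u=(k^{-1}\widehat w_1+k^{-2}\widehat w_2)(t,y,k\n\cdot y),\qquad\n\cdot\widehat w_1=0,\]
where $\widehat w_1,\widehat w_2$ and their first derivatives are $\preceq1$. Stretch the coordinate $\n\cdot y$ by the factor $k$. In the new coordinates $\widehat u$ has Lipschitz constant $\preceq k^{-1}$, so its flow maps are $2$-Lipschitz. Returning to $y$, and then to $x$, we get
\begin{equation}\label{lipn}
\Lip(U+\wt U)\le2kK^2.
\end{equation}

{\bf Step 3: the exact solution.} By \eqref{app}, \eqref{gau}, and \eqref{lipn}, Proposition \ref{NM} applies to $U+\wt U$ with $\delta=1/K'=k^{-r^2}$. It gives a solution $U'$ on $\Omega_{T'}$ with
\begin{equation}\label{exact}
\|U'-U-\wt U\|_N\le(K')^{-2/3},\qquad\|U'\|_s\le(K')^{c_s}.
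\end{equation}
By \eqref{gau}, $[U']\le1-1/K'$. Lemma \ref{Flow} (ii), with $k^r$ in place of $K$, gives $\Lip(U')\le2k^r\le K'$. This proves condition (a) of Definition \ref{Adm}. The inequalities $\log^{10}K'\le L'\le(K')^{1/200}$ hold for large $K$.

For condition (b), take $M^0=M(t,0)$, $b^0=b(t,0)$, and the ray $(m,a)$ at $y=0$. The bounds on $M^0,b^0$ follow from $\|U\|_{10}\le K^{c_{10}}$. At the origin $\chi_\ell\Phi'=1$, so \eqref{pt} and \eqref{exact} give the required approximations of $M'(t,0)$ and $b'(t,0)$. For $|t-t_0'|\le(L')^{-90}$, \eqref{ray} gives $|m||a|\le2(L')^{200}$ at the origin. Hence
\[|\nabla^2p'(t,0)|\le L'+|m\cdot\cN a|+1\le(L')^{202}.\]
The conditions \eqref{geo} are part of Proposition \ref{Wave} (1). Thus $(U',K',L',t_0')$ is admissible, in both parts of the proposition.

It remains to prove \eqref{incr} in part (ii). The mean part of $\wt U$ is $\preceq k^{-2}$ in $H^N$. The oscillating part vanishes for $|x|>1/K$, and by Proposition \ref{Wave} (3) it is $\preceq k^N/K'$ in $H^N(\Omega_{t_0})$. By Lemma \ref{Formal} and interpolation,
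\[\|\wt u\|_{C^{1-1/N}}+\|(\wt e,\wt b,\wt p)\|_{C^{1,1-1/N}}\preceq k^{-1/N}.\]
Together with \eqref{exact}, these bounds give \eqref{incr} for $K\ge K_*(N)$. This completes the proof of Proposition \ref{Iter}, and hence of Theorem \ref{Main}. \qed

\end{document}
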